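# A Yudovich theorem for compressible fluids, and long-time existence for inviscid flow with Fourier or Cattaneo–Christov heat conduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence and uniqueness for two-dimensional inviscid compressible flow with large data and merely bounded vorticity. This holds for the barotropic Euler equations and for fluids obeying Fourier's law or the Cattaneo–Christov law. In the heat-conducting cases, periodic data of size $\delta$ give solutions up to time $c\delta^{-4}$, although the vorticity is undamped. We also show that the inviscid Cattaneo–Christov system, which is not hyperbolic, is well-posed in every dimension and relaxes to the Euler–Fourier system. The main tool is an energy estimate for sound waves that needs no Lipschitz bound on the velocity.

## 1. Introduction

Write $D=\partial_t+u\cdot\nabla$. An inviscid heat-conducting fluid obeys

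$$D\rho+\rho\operatorname{div}u=0,\qquad \rho Du+\nabla P=0,\qquad \rho De+P\operatorname{div}u+\operatorname{div}q=0,\tag{1.1}$$

$$\tau(Dq-q\cdot\nabla u+q\operatorname{div}u)+q=-\kappa\nabla\theta .\tag{1.2}$$

Here $\kappa>0$ and $\tau\ge0$ are constants. The functions $P(\rho,\theta)$ and $e(\rho,\theta)$ are smooth for $\rho,\theta>0$. They satisfy $P_\rho,P_\theta,e_\theta>0$ and the Gibbs relation $\rho^2e_\rho=P-\theta P_\theta$. Equation (1.2) is Fourier's law if $\tau=0$ and the Cattaneo–Christov law if $\tau>0$.

As Christov observed [4], $y=\operatorname{div}q$ satisfies

$$\tau(\partial_ty+\operatorname{div}(uy))+y=-\kappa\Delta\theta .\tag{1.3}$$

We write $(H_\tau)$ for the closed system (1.1), (1.3). We write $(E)$ for the barotropic Euler system, that is, the first two equations of (1.1) with $P=P(\rho)$ and $P'>0$. Put $\sigma=\log\rho$ and $U=(\sigma,\theta)$. For $(E)$, the variables $\theta$ and $y$ are omitted throughout.

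### Previous results

*Well-posedness.* Crin-Barat, Kawashima and Xu [7] proved small-data global existence and the limit $\tau\to0$ for the viscous system in dimensions $d\ge3$. They list the inviscid case and the two-dimensional case as open. Angeles [1] had shown that (1.1)–(1.2) is not hyperbolic in several dimensions, so even local well-posedness was unresolved.

*Rough vorticity.* Yudovich [18] solved the planar incompressible Euler equations with $\omega=\operatorname{curl}u\in L^\infty$. To my knowledge no compressible analogue was known. The classical theory [11] requires $u\in H^s$ with $s>2$. Zhang [19, 20] allows $(\sigma,u)\in H^{7/4+}$, but requires $\omega/\rho\in H^2$, or $\omega/\rho\in H^{3/2}$ with gradient in $L^8$. In all these results $\omega$ is continuous and $\nabla u\in L^1_tL^\infty_x$. Rougher vorticities have been reached as incompressible limits of regularized flows [8, 10]. For density-dependent incompressible flow, there is a conditional result [9].

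*Lifespan.* Heat conduction does not damp vorticity, so the Shizuta–Kawashima condition [15] fails. Global results without this condition, such as [14], need additional degeneracy assumptions. For $(H_0)$ with data of size $\delta$, the energy method gives a lifespan of order $\delta^{-1}$. Perturbing around an incompressible flow costs a factor $\exp\int\|\nabla u\|_\infty dt$, and for $(E)$ this approach gains only iterated logarithms [8, 10]. The polynomial gain for $(E)$ in [16] requires vorticity much smaller than $\delta$.

### New results

On $\mathbb T^2$ define

$$\|(U,u,y)\|_{\mathcal Y}=\|U\|_{H^2}+\|u\|_{L^2}+\|\operatorname{div}u\|_{H^1}+\|y\|_{H^1}+\|\operatorname{curl}u\|_{L^\infty}.$$

Data are *admissible* if this norm is finite, $\inf\theta_0>0$, $\int y_0=0$, and $y_0=-\kappa\Delta\theta_0$ when $\tau=0$. Write $\partial U=(DU,\nabla U)$ and $\eta=1/16$.

**Theorem 1 (bounded vorticity).** *Consider $(E)$, or $(H_\tau)$ with fixed $\tau\ge0$, on $\mathbb T^2$. For all admissible data there are $T>0$ and a unique solution in $L^\infty(0,T;\mathcal Y)$ with $\inf\theta>0$. The time $T$ depends only on an upper bound for the $\mathcal Y$-norm of the data and a lower bound for $\theta_0$. Moreover:*

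1. *$\partial U\in L^4(0,T;C^\eta)$, and smooth data give smooth solutions on all of $[0,T]$.*
2. *Under these bounds, the solution depends Hölder continuously on the data in the norm $\|(U,u)\|_{L^2}+\sqrt\tau\|y\|_{H^{-1}}$.*
3. *For $(E)$, the quantity $\omega/\rho$ is transported by the flow of the log-Lipschitz field $u$.*

For example, $U_0$ may be constant and $u_0$ any divergence-free field with bounded vorticity. This includes vortex patches with no boundary regularity.

**Theorem 2 (long-time existence).** *Fix $\tau\ge0$ and a constant state $\bar U$. There are $c,C,\delta_0>0$ with the following property. If admissible data satisfy $\|(U_0-\bar U,u_0,y_0)\|_{\mathcal Y}\le\delta\le\delta_0$, then Theorem 1 holds for $(H_\tau)$ with $T=c\delta^{-4}$. On $[0,T]$,*

$$\|(U-\bar U,u,y)\|_{\mathcal Y}\le C\delta,\qquad \|\nabla\sigma\|_{H^1}\le C(\delta e^{-ct}+\delta^2),$$

$$\|(\nabla\theta,\operatorname{div}u,y)\|_{H^1}\le C(\delta e^{-ct}+\delta^3).$$

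*Along almost every particle path, $\omega/\rho$ changes by at most $C(\delta^2+\delta^5t)$.*

The flow thus survives for about $\delta^{-3}$ eddy turnover times. This is new even for smooth solutions of the Euler–Fourier system.

**Theorem 3 (all dimensions).** *Work on $\mathbb R^d$ or $\mathbb T^d$, with $d\ge2$ and an integer $s>d/2+1$. Assume*

$$(U_0-\bar U,u_0)\in H^s,\qquad q_0,\ \operatorname{div}q_0\in H^{s-1},\qquad\inf\theta_0>0.$$

*For each $\tau>0$, system (1.1)–(1.2) has a unique local solution that is continuous in time with values in these spaces. It depends continuously on the data. For $\tau\le1$ the solutions exist on a common interval $[0,T]$. As $\tau\to0$, $(U,u)$ converges in $C([0,T];H^{s-1}_{\rm loc})$ to the solution of $(H_0)$. On $\mathbb T^d$, the condition $q\in H^s$ is in general not propagated.*

I do not prove global existence, optimality of the exponent $4$, or uniformity in $\tau$ of the constants in Theorems 1 and 2.

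### The idea

The strain of $u$ amplifies sound waves, and bounded vorticity only places the strain in BMO. However, sound moves relative to the fluid. Along a ray with direction $n$ and speed $c\neq0$,

$$\tfrac{d}{dt}u=Du+c\,(n\cdot\nabla)u,$$

and $Du$ is a pressure gradient. In two dimensions, $(n\cdot\nabla)u$ determines $\nabla u$ up to the divergence and the curl. So the strain is essentially a total derivative along rays.

The direction $n$ also turns at an unbounded rate, so one integration by parts does not suffice. We instead integrate the strain one scale at a time. This construction is inspired by Tao's caloric gauge [17].

We also use the wave–transport viewpoint of Luk and Speck [13], short-time Strichartz estimates in the spirit of Bahouri and Chemin [2], compensating functionals [15, 3], and Yudovich's uniqueness argument.

Below, $\|\cdot\|_p$ is the $L^p$ norm. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the operator norm on $L^2$.

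## 2. Smooth solutions and uniqueness

Let $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$ and $\mathbb P=I-\mathbb Q$. For $r=\mathbb Qq$, equation (1.3) becomes

$$\tau(\partial_tr+\mathbb Q(u\operatorname{div}r))+r+\kappa\nabla\theta=0.\tag{2.1}$$

For an arbitrary field $r$, set $g=\mathbb Qr$ and

$$B(u,r):=\mathbb Q(u\operatorname{div}g)-u\cdot\nabla g=\mathbb Q(g\operatorname{div}u-g\cdot\nabla u)+\mathbb P(g_j\nabla u_j).$$

To check the identity, compare divergences and use $u\cdot\nabla g=\nabla(u\cdot g)-g_j\nabla u_j$. The divergence and curl of $B$ are bilinear in $\nabla u$ and $\nabla g$. Hence

$$\|B\|_{H^s}\lesssim\|\nabla u\|_\infty\|g\|_{H^s}+\|\nabla g\|_\infty\|u\|_{H^s},\qquad \|B\|\lesssim\min\big(\|\nabla u\|_\infty\|g\|,\ \|u\|\,\|\nabla g\|_\infty\big).\tag{2.2}$$

Consider the system

$$\begin{aligned}\theta\rho P_\rho(D\sigma+\operatorname{div}u)&=0,&\quad \theta\rho Du+\theta\rho P_\rho\nabla\sigma+\theta P_\theta\nabla\theta&=0,\\ \rho e_\theta D\theta+\theta P_\theta\operatorname{div}u+\operatorname{div}r&=0,& \kappa^{-1}(\tau Dr+\tau B(u,r)+r)+\nabla\theta&=0.\end{aligned}\tag{2.3}$$

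For $\tau>0$ it is symmetric hyperbolic in $V=(U-\bar U,u,r)$. By (2.2), the term $B$ is Lipschitz on bounded subsets of $H^s$, both in the $H^s$ norm and in the $L^2$ norm. The standard theory [11] therefore gives local existence, uniqueness and continuous dependence in $H^s$.

We have $Dr+B=\partial_tr+\mathbb Q(u\operatorname{div}r)+u\cdot\nabla\mathbb Pr$. Pairing the last equation of (2.3) with $\mathbb Pr$ shows that $\mathbb Pr=0$ is preserved. Thus (2.1) holds when $r_0=\mathbb Qq_0$.

Let $A_0(U)$ be the diagonal coefficient of $DV$ in (2.3), and let

$$\mathcal E_s=\sum_{|j|\le s}\int A_0\,\partial_x^jV\cdot\partial_x^jV .$$

Divide each equation by its entry of $A_0$ before differentiating. The terms coupling $\nabla\theta$ and $\operatorname{div}r$ cancel. The commutator with $(\rho e_\theta)^{-1}\operatorname{div}r$ contributes

$$O\big(\|y\|_\infty\mathcal E_s+\|\nabla U\|_\infty\|r\|_{H^s}\mathcal E_s^{1/2}\big).$$

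The Moser inequalities, (2.2) and Young's inequality now give

$$\mathcal E_s'+\kappa^{-1}\|r\|_{H^s}^2\lesssim\big(1+\|\nabla U\|_\infty^2+\|\nabla u\|_\infty+\|y\|_\infty+\sqrt\tau\|\nabla r\|_\infty\big)\mathcal E_s .\tag{2.4}$$

The constant depends on the range of $U$ but not on $\tau$. The same calculation applies when $\tau=0$, with $r=-\kappa\nabla\theta$, and to $(E)$.

**Lemma 4 (uniqueness).** *Consider two solutions with $r$ a gradient, $U$ in a compact set of states, and $V$ bounded in $L^2\cap L^\infty$. Suppose $\|\nabla V(t)\|_p\le pK(t)$ for all $p\ge2$, where $K\in L^1(0,T)$. Let $\tilde V$ be their difference and $d(t)=\int A_0\tilde V\cdot\tilde V$. Then $d(t)\le Cd(0)^{\vartheta}$ for some $\vartheta>0$.*

*Proof.* Since $\tilde r$ is a gradient,

$$\int\tilde r\cdot\mathbb Q(u\operatorname{div}\tilde r)=\int\Big(\tfrac12|\tilde r|^2\operatorname{div}u-\partial_iu_j\,\tilde r_i\tilde r_j\Big).$$

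Use this in the energy identity for the differences of (2.1) and of the first three equations of (2.3). With $V_1,V_2$ the two solutions, we get

$$d'\lesssim\int(|\nabla V_1|+|\nabla V_2|)\,A_0\tilde V\cdot\tilde V\lesssim pK(t)\,d^{1-1/p}.$$

Choose $p=2+|\log d|$ and apply Osgood's lemma. ∎

**Proof of Theorem 3.** Since $\|y\|_\infty\lesssim\|r\|_{H^s}$, inequality (2.4) gives

$$\mathcal E_s'+(2\kappa)^{-1}\|r\|_{H^s}^2\lesssim(1+\mathcal E_s)^2 .$$

On a short interval independent of $\tau\le1$, this bounds $(U-\bar U,u)$ in $L^\infty H^s$, $r$ in $L^2H^s$, and $\partial_t(U,u)$ in $L^2H^{s-1}$. The last bound keeps $U$ in a compact set of states.

Now solve the linear transport equation (1.2) for $q\in C([0,T];H^{s-1})$. Its solution depends continuously on $(q_0,u,\theta)$, and

$$\tfrac d{dt}\|q\|_{H^{s-1}}+\tau^{-1}\|q\|_{H^{s-1}}\le C\|u\|_{H^s}\|q\|_{H^{s-1}}+\kappa\tau^{-1}\|\nabla\theta\|_{H^{s-1}}.$$

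So $q$ is bounded uniformly in $\tau$. Both $\operatorname{div}q$ and $\operatorname{div}r$ solve the linear equation (1.3) with the same data, so they coincide. This proves existence. Conversely, every solution in the stated class gives a solution of (2.3), which proves uniqueness.

As $\tau\to0$, the uniform bounds give compactness in $C([0,T];H^{s-1}_{\rm loc})$. By (1.2), $q+\kappa\nabla\theta\to0$ in distributions. Every limit solves $(H_0)$, and the limit is unique by Lemma 4.

Finally, take $U$ constant, $f\in H^s(\mathbb T)\setminus H^{s+1}(\mathbb T)$, and

$$u=(f(x_2),0,\dots,0),\qquad q=e^{-t/\tau}\,(tf'(x_2),1,0,\dots,0).$$

This is a solution with $q(0)$ constant and $q(t)\notin H^s$ for $t>0$. ∎

By (2.4), smooth data give smooth local solutions of all our systems. On $\mathbb T^2$ we have the logarithmic inequality

$$\|\nabla v\|_\infty\lesssim(1+\|\operatorname{div}v\|_\infty+\|\operatorname{curl}v\|_\infty)\log(2+\|v\|_{H^3}).$$

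Applying it to $u$ and $\sqrt\tau\,r$ in (2.4) gives the following criterion.

**Continuation criterion.** *A smooth solution extends past $T<\infty$ if $U$ stays in a compact set of states and $\int_0^T(\|\partial U\|_\infty^2+\|\omega\|_\infty)\,dt<\infty$.*

## 3. The setting in two dimensions

Introduce the positive functions

$$\alpha=P_\rho,\qquad\beta=P_\theta/\rho,\qquad\gamma=\theta P_\theta/(\rho e_\theta),\qquad\nu=\kappa/(\rho e_\theta).$$

Then (1.1) reads

$$D\sigma=-\operatorname{div}u,\qquad Du=-\alpha\nabla\sigma-\beta\nabla\theta,\qquad D\theta-\gamma D\sigma=-y/(\rho e_\theta).\tag{3.1}$$

Using $\operatorname{tr}(\nabla u)^2=(\operatorname{div}u)^2-2\det\nabla u$ and (1.3), we obtain

$$D^2\sigma=\operatorname{div}(\alpha\nabla\sigma+\beta\nabla\theta)+(D\sigma)^2-2\det\nabla u,\tag{3.2}$$

$$\tau(D^2\theta-\gamma D^2\sigma)+D\theta-\gamma D\sigma=\nu\Delta\theta+\tau Q,\tag{3.3}$$

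$$|D(\omega/\rho)|\lesssim|\nabla\sigma|\,|\nabla\theta|.\tag{3.4}$$

Here $Q$ is a quadratic form in $DU$ with coefficients smooth in $U$. For $(E)$ we have $D(\omega/\rho)=0$.

Define

$$N(t)=\|\partial U\|_{H^1}+\|\omega\|_\infty,\qquad L(t)=N(t)+\|\partial U\|_{C^\eta}.$$

**Standing assumption for Sections 3–7.** The solution is smooth, $U$ takes values in a compact convex set $\mathcal K$ of states, and $\|u\|_\infty+N\le K$. Implicit constants may depend on $K$, $\mathcal K$ and $\tau$. In particular $N\lesssim1$. No bound on $L$ is assumed.

Let $\|g\|_*=\|g\|+\|g\|_{\rm BMO}$. We use the standard estimates

$$\|g\|_p\lesssim p\|g\|_*,\qquad\|g\|_*\lesssim\min(\|g\|_\infty,\|g\|_{H^1}),\qquad\|fg\|_*\lesssim\|f\|_{C^{1/2}}\|g\|_* .$$

Riesz transforms are bounded on BMO. Therefore

$$\|\nabla u\|_*+\|\partial U\|_*\lesssim N,\qquad\|\operatorname{div}u\|_\infty+\|Du\|_{C^\eta}\lesssim L.$$

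We write $O_p(X)$ for a function whose $L^p$ norm is $\lesssim X$. For operators, $T_1\equiv T_2$ means $\|T_1-T_2\|\lesssim L$.

## 4. A commutator calculus

Write $\xi=|\xi|n$, with $n=(\cos\varphi,\sin\varphi)$ and $n^\perp=(-\sin\varphi,\cos\varphi)$. Set $\varphi=0$ at $\xi=0$. Put $\partial_n=n\cdot\nabla_x$ and $\partial_{n^\perp}=n^\perp\cdot\nabla_x$.

Let $\Lambda$ and $R$ be the Fourier multipliers $|\xi|$ and $e^{i\varphi}$. Then $R$ is unitary and $R\Lambda=-i(\partial_1+i\partial_2)$. For a symbol $m(x,\varphi)=\sum_km_k(x)e^{ik\varphi}$, put

$$\operatorname{Op}(m)=\sum_km_kR^k.$$

We write $|m|_X$ for the supremum of $\|\partial_\varphi^jm(\cdot,\varphi)\|_X$ over $\varphi$ and over $j$ up to a sufficiently large fixed order.

**Lemma 5.** *The following hold, with constants growing polynomially in $|k|$.*

- **(a)** $\|[R^k,g]\|\lesssim\|g\|_*$.
- **(b)** $\|[\Lambda,g]+i\operatorname{Op}(\partial_ng)\|\lesssim\|\nabla g\|_*$. *In particular,* $\|[\Lambda,g]\|\lesssim\|\nabla g\|_\infty$.
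- **(c)** *Both $[R^k,g]\Lambda$ and $\Lambda[R^k,g]$ differ from $\operatorname{Op}(ke^{ik\varphi}\partial_{n^\perp}g)$ by operators of norm $\lesssim\|\nabla g\|_*$.*
- **(d)** *$[R^k,g]$ maps $L^2\to L^4$ and $L^{4/3}\to L^2$, with norm $\lesssim\|\nabla g\|_8$.*

*Proof.* On $\mathbb R^2$, (a) is the Coifman–Rochberg–Weiss theorem [6]. Cohen's theorem [5] states that the operator with kernel

$$\text{p.v. }\frac{g(x)-g(x')-\nabla g(x')\cdot(x-x')}{|x-x'|^3}$$

has norm $\lesssim\|\nabla g\|_{\rm BMO}$ on $L^2(\mathbb R^2)$. Up to a constant factor, this operator is $f\mapsto[\Lambda,g]f+i\operatorname{Op}(n)\cdot(f\nabla g)$. Together with (a), this gives (b).

Both bounds transfer to $\mathbb T^2$. Test them on mean-zero trigonometric polynomials multiplied by a cutoff whose scale tends to infinity. The constant modes are controlled by the $L^2$ part of $\|\cdot\|_*$.

For (c) with $k=1$, write

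$$[R,g]\Lambda=[R\Lambda,g]-R[\Lambda,g],\qquad\Lambda[R,g]=[R\Lambda,g]-[\Lambda,g]R.$$

The operator $[R\Lambda,g]$ is multiplication by $-i(\partial_1+i\partial_2)g=e^{i\varphi}(\partial_{n^\perp}g-i\partial_ng)$. Now apply (a) and (b). For general $k$, use Leibniz's rule, the identity $[R^{-1},g]=-R^{-1}[R,g]R^{-1}$, and (a).

For (d), Morrey's inequality bounds the kernel by $C_k\|\nabla g\|_8|x-x'|^{-5/4}$. Since $|x|^{-5/4}\in L^{4/3}(\mathbb T^2)$, Young's inequality applies. ∎

Summing Fourier series in $\varphi$, part (a) gives

$$\|\operatorname{Op}(m)\operatorname{Op}(g)-\operatorname{Op}(mg)\|\lesssim|m|_\infty|g|_*.\tag{4.1}$$

For every $n$ we have

$$\omega=n^\perp\cdot\partial_nu-n\cdot\partial_{n^\perp}u,\qquad\operatorname{div}u=n\cdot\partial_nu+n^\perp\cdot\partial_{n^\perp}u.\tag{4.2}$$

Since $\partial_j=i\Lambda\operatorname{Op}(n_j)$, part (c) and (4.2) give

$$[D,R^k]=-[R^k,u_j]\partial_j\equiv-\operatorname{Op}(ike^{ik\varphi}\,n^\perp\cdot\partial_nu).$$

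For a smooth function $c=c(U)$, part (c) also gives $[R^k,c]\Lambda\equiv0$. Combining these facts with (b), we obtain

$$[D+ic\Lambda,\operatorname{Op}(m)]=\operatorname{Op}\big(Dm+c\,\partial_nm-(n^\perp\cdot\partial_nu)\,\partial_\varphi m\big)+O\big(L|m|_\infty+|\nabla m|_*\big).\tag{4.3}$$

A **strain operator** is an operator of the form $G=\operatorname{Op}\big(\sum g_{ij}(U,\varphi)\partial_iu_j\big)$, with smooth complex coefficients $g_{ij}$. Such operators have three properties.

- They map $L^4\to L^2$ and $L^2\to L^{4/3}$, with norm $\lesssim N$.
- For smooth $f$, we have $Gf(U)\equiv f(U)G$. This follows from (d).
- We can write $G\equiv\operatorname{Op}(h\cdot\partial_nu)\equiv\operatorname{Op}(h'\cdot\partial_{n^\perp}u)$ with smooth $h(U,\varphi)$ and $h'(U,\varphi)$. This follows from (4.2).

Their norm on $L^2$ is not controlled by $L$.

## 5. Removing the strain

This is the main estimate of the paper.

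**Proposition 6.** *Let $c_j(U)$ be finitely many smooth real functions, nowhere zero and everywhere pairwise distinct. Let $\mathcal L=D+i\operatorname{diag}(c_j)\Lambda$, and let $G$ be a matrix of strain operators. Then there is an operator $S(t)$ such that*

$$\mathcal LS\equiv S(\mathcal L-G),\qquad\|S-I\|\le\min(\tfrac12,CN).$$

*Consequently, if $\mathcal Lw=Gw+f$, then*

$$\tfrac12\tfrac d{dt}\|Sw\|^2=\operatorname{Re}\langle Sf,Sw\rangle+O(L\|w\|^2).\tag{5.1}$$

*Proof.* **Step 1: mollification.** Let $\chi_\mu$ be a standard mollifier supported in $|x|\le\mu\le1$, and put $u^\mu=\chi_\mu*u$. We claim that

$$\|\nabla u^\mu\|_\infty+\|\partial_\mu u^\mu\|_\infty\lesssim N\mu^{-1/4},\qquad\|D\partial_\mu u^\mu\|_\infty\lesssim L\mu^{\eta-1}.\tag{5.2}$$

The first bound follows from $\|\nabla u\|_8\lesssim N$. For the second, write

$$D\partial_\mu u^\mu=(\partial_\mu\chi_\mu)*Du+\int\partial_\mu\chi_\mu(x-x')\,(u(x)-u(x'))\cdot\nabla u(x')\,dx'.$$

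The kernel has mean zero, so the first term is $O(L\mu^{\eta-1})$. The second is $O(N^2\mu^{-1/2})$ by the inequalities of Morrey and Hölder.

Fix a small $\mu_0$, to be chosen in Step 4, and put $\tilde u=u-u^{\mu_0}$. Integrating (5.2) in $\mu$ gives

$$\|\tilde u\|_\infty\lesssim N\mu_0^{3/4},\qquad\|D\tilde u\|_\infty\lesssim L.$$

Constants in bounds displaying the factor $\mu_0^{3/4}$ are independent of $\mu_0$. Other constants may depend on it.

**Step 2: diagonal entries.** Fix $j$, put $c=c_j$, and write $G_{jj}\equiv\operatorname{Op}(h\cdot\partial_nu)$. For $v\in\mathbb R^2$, define a differential operator on the circle by

$$\Gamma(v)=c^{-1}\big((n^\perp\cdot v)\,\partial_\varphi-h\cdot v\big).$$

It is linear in $v$, and its coefficients depend on $U(t,x)$. For each $(t,x)$, solve

$$\partial_\mu m=\Gamma(\partial_\mu u^\mu)\,m\quad(0\le\mu\le\mu_0),\qquad m|_{\mu=\mu_0}=1.\tag{5.3}$$

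This is a linear transport equation in $(\mu,\varphi)$ with real velocity. By (5.2), its coefficients and all their $\varphi$-derivatives are $O(N\mu^{-1/4})$, which is integrable. Its propagator is therefore bounded on each $C^k(S^1)$, and

$$|m-1|_\infty\lesssim N\mu_0^{3/4}.$$

Set $Y_i=\partial_im-\Gamma(\partial_iu^\mu)m$. When we differentiate in $\mu$, the terms containing $\partial_\mu\partial_iu^\mu$ cancel. We obtain

$$\partial_\mu Y_i=\Gamma(\partial_\mu u^\mu)Y_i+[\Gamma(\partial_\mu u^\mu),\Gamma(\partial_iu^\mu)]\,m+(\partial_i\Gamma)(\partial_\mu u^\mu)\,m.$$

Similarly,

$$\partial_\mu Dm=\Gamma(\partial_\mu u^\mu)Dm+\Gamma(D\partial_\mu u^\mu)\,m+(D\Gamma)(\partial_\mu u^\mu)\,m.$$

In $\partial_i\Gamma$ and $D\Gamma$, the derivative falls on $U$. By (5.2), the source terms and their $\varphi$-derivatives are $O(N^2\mu^{-1/2}+L\mu^{\eta-1})$, which is again integrable. At $\mu=\mu_0$ we have $Dm=0$ and $|Y_i|_\infty\lesssim N$.

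From now on, $m$ denotes the value at $\mu=0$. We have proved

$$|Dm|_\infty+|\partial_im-\Gamma(\partial_iu)m|_\infty\lesssim L.\tag{5.4}$$

It follows that $|\nabla m|_4\lesssim L$, and so $|m|_{C^{1/2}}\lesssim1+L$. Using (5.4) again,

$$|\nabla m|_*\lesssim L+N(1+L)\lesssim L.$$

Multiply the second expression in (5.4) by $cn_i$ and sum over $i$. This gives

$$\big|c\,\partial_nm-(n^\perp\cdot\partial_nu)\partial_\varphi m+m\,h\cdot\partial_nu\big|_\infty\lesssim L.$$

By (4.3) and (4.1), the operator $M_j=\operatorname{Op}(m)$ satisfies $[D+ic_j\Lambda,M_j]\equiv-M_jG_{jj}$. Let $M=\operatorname{diag}(M_j)$, and let $G^{\rm d}$ be the diagonal part of $G$. Then

$$\mathcal LM\equiv M(\mathcal L-G^{\rm d}),\qquad\|M-I\|\lesssim N\mu_0^{3/4}.\tag{5.5}$$

**Step 3: off-diagonal entries.** For $j\ne l$, write $G_{jl}\equiv\operatorname{Op}(h'\cdot\partial_{n^\perp}u)$. Define $J_{jj}=0$ and

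$$J_{jl}=\operatorname{Op}(\psi)\cdot[R,\tilde u],\qquad\psi=\frac{ie^{-i\varphi}h'}{c_j-c_l}.$$

Then $\|J\|\lesssim N\mu_0^{3/4}$. By Lemma 5(d), the product of $J$ with a strain operator, in either order, is $\equiv0$.

The operators $[\Lambda,\operatorname{Op}(\psi)]$ and $[\Lambda,c_l]$ are $\equiv0$. Hence Lemma 5(c) and (4.1) give

$$ic_j\Lambda J_{jl}-iJ_{jl}c_l\Lambda\equiv i(c_j-c_l)\operatorname{Op}(e^{i\varphi}\psi\cdot\partial_{n^\perp}\tilde u)\equiv-G_{jl}.$$

The last step uses $\|\nabla u^{\mu_0}\|_\infty\lesssim N$. Next,

$$[D,J_{jl}]=[D,\operatorname{Op}(\psi)]\cdot[R,\tilde u]+\operatorname{Op}(\psi)\cdot\big([R,D\tilde u]+[[D,R],\tilde u]\big).$$

By (4.3), both $[D,\operatorname{Op}(\psi)]$ and $[D,R]$ are $\equiv$ strain operators. The first and third terms are thus, up to $\equiv$, sums of $L^4$ functions times commutators $[R^k,\tilde u]$, composed with bounded operators. They are $\equiv0$ by Lemma 5(d). The second term is $\equiv0$ because $\|D\tilde u\|_\infty\lesssim L$. Therefore

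$$[\mathcal L,J]\equiv-(G-G^{\rm d}).\tag{5.6}$$

**Step 4: conclusion.** Put $S=M(I+J)$. By (5.5) and (5.6),

$$\mathcal LS\equiv M(\mathcal L-G^{\rm d})(I+J)\equiv M\big((I+J)\mathcal L-G\big)\equiv S(\mathcal L-G).$$

Choose $\mu_0$, depending only on the standing bounds, so that $\|S-I\|\le\frac12$. By Lemma 5(b),

$$\tfrac12\tfrac d{dt}\|v\|^2=\operatorname{Re}\langle\mathcal Lv,v\rangle+O(L\|v\|^2)$$

for every smooth $v$. Taking $v=Sw$ proves (5.1). ∎

## 6. The acoustic energy

Let $\nabla^\perp=(-\partial_2,\partial_1)$, and let $\Lambda^{-1}$ vanish on constants. Define

$$a=D^2U,\qquad b=\Lambda DU+\Lambda^{-1}\nabla^\perp\cdot(\omega\nabla U),\qquad z=a_2-\gamma a_1.$$

The indices $1,2$ refer to $\sigma,\theta$. The correction in $b$ will absorb the only term containing $\nabla\omega$.

Let $\hat a=a_1$ for $(E)$ and $(H_0)$, and let $\hat a=a$ when $\tau>0$. Put

$$Z=\|\hat a\|+\|b\|+\|DU\|,\qquad Z_+=Z+N^2.$$

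By (3.2) and (3.3), $Z_+\lesssim N$. The definition of $b$ gives

$$\nabla DU=i\operatorname{Op}(n)b+O_4(N^2),\qquad\|DU\|_{H^1}\lesssim Z+N\|\nabla U\|.\tag{6.1}$$

Equations (3.2) and (3.3) then give

$$\nu\Delta\theta=\tau z+O_4(Z_+),\qquad\alpha\Delta\sigma=a_1-\beta\Delta\theta+O_4(N^2).\tag{6.2}$$

In particular,

$$\|\partial U\|_{H^1}\lesssim Z_+.\tag{6.3}$$

Write $F_1\simeq F_2$ if $F_1-F_2$ is a sum of strain operators applied to components of $(\hat a,b)$, plus $O_2(LZ_+)$. Since $\nabla^2U=\operatorname{Op}(n\otimes n)\Delta U$, equations (6.1) and (6.2) show that

$$f(U)\,\partial_iu_j\,\nabla\partial U\simeq0\quad\text{for every smooth }f.\tag{6.4}$$

Products of $\partial U$ with $\nabla\partial U$ or with $\hat a$ are $O_2(LZ_+)$. So are cubic expressions in $(\nabla u,\partial U)$.

**Lemma 7.** *We have*

$$Db\simeq\Lambda a,\qquad Da_1+\alpha\Lambda b_1+\beta\Lambda b_2\simeq0,\qquad\tau(Da_2-\gamma Da_1)+z+\nu\Lambda b_2\simeq0.\tag{6.5}$$

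*When $\tau=0$, the last relation improves to $z+\nu\Lambda b_2=O_2(LZ_+)$.*

*Proof.* First, $D\Lambda DU=\Lambda a-[\Lambda,u_j]\partial_jDU\simeq\Lambda a$, by Lemma 5(b) and (6.1).

The operator $\Lambda^{-1}\nabla^\perp$ equals $i\operatorname{Op}(n^\perp)$ up to a multiple of the mean-value operator. The commutator of the latter with $D$ is $\equiv0$. By (4.3), $[D,\Lambda^{-1}\nabla^\perp]$ is therefore $\equiv$ a strain operator. Applied to $\omega\nabla U=O_4(N^2)$, it gives $O_2(LN^2)$. Also $D(\omega\nabla U)=O_2(LZ_+)$ by (3.4) and (6.3). This proves $Db\simeq\Lambda a$.

Next, $\Delta u=\nabla\operatorname{div}u+\nabla^\perp\omega$ and $\nabla^\perp\omega\cdot\nabla U=\nabla^\perp\cdot(\omega\nabla U)$. Hence

$$\begin{aligned}D\Delta U&=\Delta DU-2\partial_iu_j\,\partial_{ij}U-\Delta u\cdot\nabla U\\&=-\Lambda b-2\partial_iu_j\,\partial_{ij}U+\nabla D\sigma\cdot\nabla U\ \simeq\ -\Lambda b.\end{aligned}\tag{6.6}$$

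By (3.1) and (6.4), we also have

$$D\det\nabla u=\operatorname{cof}(\nabla u):\nabla Du-\operatorname{div}u\,\det\nabla u\simeq0.$$

Applying $D$ to (3.2) and (3.3) now gives the other two relations. If $\tau=0$, then $\nabla^2\theta=O_4(Z_+)$ by (6.2). In that case (6.6) gives $D\Delta\theta=-\Lambda b_2+O_2(LZ_+)$, which yields the improvement. ∎

**Proposition 8.** *There is an energy $\mathcal E\sim\|\hat a\|^2+\|b\|^2$, with equivalence constants independent of $K$, such that*

$$\mathcal E'+c\mathcal D\lesssim LZ_+Z+L^2Z_+^2.\tag{6.7}$$

*Here $\mathcal D=0$ for $(E)$, $\mathcal D=\|z\|^2$ for $\tau>0$, and $\mathcal D=\|z\|^2+\|\Lambda b_2\|^2$ for $\tau=0$.*

*Proof.* **The case $\tau>0$.** By (6.5),

$$Da+A\Lambda b+\tau^{-1}(0,z)\simeq0,\qquad A=\begin{pmatrix}\alpha&\beta\\\gamma\alpha&\gamma\beta+\nu/\tau\end{pmatrix}.$$

Define a positive symmetric matrix $H(U)$ by

$$a\cdot Ha=a_1^2+\frac{\tau\beta}{\gamma\nu}(a_2-\gamma a_1)^2.$$

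Then $HA=\operatorname{diag}(\alpha,\beta/\gamma)$. So $A$ is self-adjoint and positive with respect to $H$. It is not a scalar matrix, so its eigenvalues $c_1^2,c_2^2$ are distinct.

Choose a smooth matrix of eigenvectors $\Phi(U)$ with $\Phi^TH\Phi=I$, and set

$$w^\pm=\Phi^{-1}a\mp i\operatorname{diag}(c_1,c_2)\,\Phi^{-1}b.$$

Commuting $D$ or $\Lambda$ with a function of $U$ costs $O(L)$. Thus $w=(w^+,w^-)$ satisfies

$$\mathcal Lw=Gw+f+O_2(LZ_+),\qquad f^\pm=-\tau^{-1}\Phi^{-1}(0,z),$$

with the four distinct nonzero speeds $\pm c_1,\pm c_2$. Take $\mathcal E=\frac12\|Sw\|^2$. Since $\|S-I\|\lesssim N$,

$$\operatorname{Re}\langle Sf,Sw\rangle=-2\int\frac{\beta}{\gamma\nu}z^2+O(NZ^2).$$

Now (5.1) gives (6.7).

**The system $(E)$.** Argue in the same way with $w^\pm=a_1\mp i\sqrt\alpha\,b_1$ and $f=0$.

**The case $\tau=0$.** Use $w^\pm=a_1\mp i\sqrt\alpha\,b_1$ again, now with $f^\pm=-\beta\Lambda b_2$. Set

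$$\mathcal E=\tfrac12\|Sw\|^2+\int\frac\beta\gamma b_2^2.$$

Since $b_2$ has mean zero, $\|b_2\|_4\lesssim\|\Lambda b_2\|$. So strain terms that act on $b_2$, or are paired with it, contribute $O(NZ\|\Lambda b_2\|)$. By (5.1),

$$\tfrac12\tfrac d{dt}\|Sw\|^2=-2\int\beta a_1\Lambda b_2+O\big(LZ_+Z+NZ\|\Lambda b_2\|\big).$$

For the second part of $\mathcal E$, use $Db_2\simeq\Lambda a_2$, the relation $a_2=\gamma a_1-\nu\Lambda b_2+O_2(LZ_+)$, and Lemma 5(b). These give

$$\tfrac d{dt}\int\frac\beta\gamma b_2^2=2\int\beta a_1\Lambda b_2-2\int\frac{\beta\nu}\gamma|\Lambda b_2|^2+O\big(LZ_+(Z+\|\Lambda b_2\|+LZ_+)\big).$$

Add the two identities. Then apply Young's inequality and $\|z\|\lesssim\|\Lambda b_2\|+LZ_+$.

In all three cases $\|S-I\|\le\frac12$, so the equivalence constants do not depend on $K$. ∎

## 7. Control of $L$

**Lemma 9.** *Let $I$ be a time interval with $|I|\le1$. Let $A$ be the matrix above, or the scalar $\alpha$. Suppose that $W=(Y,X)$ is smooth, that $X$ is a spatial gradient, and that*

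$$DY-A\operatorname{div}X=f,\qquad DX-\nabla Y=g.$$

*Then $\|W\|_{L^4(I;C^\eta)}\lesssim\mathcal M:=\sup_I\big(\|W\|_{H^1}+\|(f,g)\|_8\big)$.*

*Proof.* Free waves on $\mathbb R^2$ at frequency $2^j$ satisfy the Strichartz estimate [12]

$$\|v\|_{L^4L^\infty}\lesssim2^{-j/4}\|\nabla_{t,x}v(0)\|.$$

Summing fourth powers over $j$ bounds the $L^4_t\dot C^{1/4}_x$ seminorm of any free wave by its energy norm.

The space and time derivatives of $u$ and $U$ are bounded in $L^\infty_tL^8_x$. Hence $u$ and $A$ are $C^{3/4}$ in $(t,x)$, with bounded norms.

Fix $0<\mu\le1$ and put $\ell=\mu^{2/3}$. Split $I$ into $O(1/\ell)$ intervals of length at most $\ell$. Cover $\mathbb T^2$ by discs $B(x_0,\ell)$ with bounded overlap. Fix one interval, starting at $t_0$, and one disc. Freeze $u$ and $A$ at $(t_0,x_0)$.

Let $B'=B(x_0,C\ell)$, where $C-2$ exceeds all propagation speeds. Extend $W(t_0)|_{B'}$ to $\mathbb R^2$ as follows. Subtract a constant from $Y$ and an affine function from the potential of $X$, cut off inside $2B'$, and add back what was subtracted. By Poincaré's inequality, the extension can be chosen with $\dot H^1$ seminorm $\lesssim\|\nabla W(t_0)\|_{L^2(2B')}$.

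Let $W^\flat$ solve the frozen homogeneous system with these data. After a Galilean change of variables and diagonalization of $A$, its components are free waves. Therefore

$$\|W^\flat\|_{L^4\dot C^{1/4}}\lesssim\|\nabla W(t_0)\|_{L^2(2B')}.$$

The difference $W-W^\flat$ solves the frozen system with a source that is $O(\ell^{3/4}\mathcal M)$ in $L^2(B')$. The energy inequality on a cone gives, throughout the time interval,

$$\|W-W^\flat\|_{L^2(B(x_0,2\ell))}\lesssim\ell^{7/4}\mathcal M.$$

Let $\zeta_\mu=\mu^{-2}\zeta(\cdot/\mu)$, where $\zeta$ is smooth, has mean zero, and is supported in the unit disc. On $B(x_0,\ell)$,

$$|\zeta_\mu*W|\lesssim\mu^{-1}\ell^{7/4}\mathcal M+\mu^{1/4}\|W^\flat(t)\|_{\dot C^{1/4}}.$$

For the second term, sum fourth powers over the discs and the time intervals. This gives

$$\|\zeta_\mu*W\|_{L^4(I;L^\infty)}\lesssim\big(\mu^{-1}\ell^{7/4}+(\mu/\ell)^{1/4}\big)\mathcal M\lesssim\mu^{1/12}\mathcal M.$$

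Finally,

$$\|W\|_{C^\eta}\lesssim\|W\|+\sum_{\mu=2^{-j}\le1}\mu^{-\eta}\big(\|(\chi_{\mu/2}-\chi_\mu)*W\|_\infty+\|\mu\nabla\chi_\mu*W\|_\infty\big).$$

The sum converges in $L^4(I)$ because $\eta<1/12$. ∎

**Corollary 10.** *Let $|I|\le1$ and $N_I=\sup_IN$. Then*

$$\|\partial\sigma\|_{L^4(I;C^\eta)}\lesssim\sup_IZ_+,\qquad\|L\|_{L^4(I)}+\|D^2U\|_{L^2(I;L^2)}\lesssim N_I.$$

*Proof.* For $(E)$ and for $\tau>0$, apply Lemma 9 to $(DU,\nabla U)$. By (3.2), (3.3) and (6.3), we have $\mathcal M\lesssim\sup_IZ_+$. Also $\|D^2U\|\le Z$.

For $\tau=0$, apply Lemma 9 to $(D\sigma,\nabla\sigma)$, treating $\beta\Delta\theta$ as a source. This is allowed because (3.3) gives

$$\|\nabla\theta\|_{C^\eta}+\|\Delta\theta\|_8\lesssim\|DU\|_{H^1}.\tag{7.1}$$

It remains to bound $D\theta$ and $D^2\theta$. By (6.1),

$$\|D\theta\|_{C^\eta}\lesssim N+\|b_2\|_4\lesssim N+N^{1/2}\mathcal D^{1/4}.$$

Hence $\|L\|_{L^4(I)}^2\lesssim N_I^2+N_I(\int_I\mathcal D)^{1/2}$. On the other hand, (6.7) gives $\int_I\mathcal D\lesssim N_I^2(1+\|L\|_{L^4(I)}^2)$. Young's inequality yields $\int_I\mathcal D\lesssim N_I^2$, and both claims follow. ∎

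## 8. Proof of Theorem 1

First take smooth data. Let $\mathcal K$ be a compact convex set of states containing a fixed neighbourhood of the range of $U_0$. Let $C_0$ denote constants that depend only on $\mathcal K$ and the $\mathcal Y$-bound on the data.

Suppose the standing assumption holds on $[0,T]$ with $T\le1$. By Corollary 10,

$$\int_0^T(L+L^2)\,dt\le C_KT^{1/2}.$$

By (3.1) and (3.4), the quantities $U$, $u$ and $\omega/\rho$ change by at most $C_KT^{1/2}$ along particle paths. By (6.7), $\mathcal E(t)\le C_0+C_KT^{1/2}$.

Corollary 10 also bounds $\partial_t\partial U$ in $L^2_tL^2_x$. Interpolating with the $H^1$ bound gives

$$\|\partial U(t)-\partial U(0)\|_4\le C_KT^{1/4}.$$

The definition of $b$ and equations (3.2), (3.3) give, with a constant independent of $K$,

$$\|\partial U\|_{H^1}\le C_0\big(\mathcal E^{1/2}+\|\partial U\|_4+\|\partial U\|_4^2+\|\omega\|_\infty^2\big).$$

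Altogether,

$$\|u\|_\infty+N\le C_0+C_KT^{1/4}.$$

Take $K=2C_0$ and then $T$ small. The standing assumption improves strictly. By continuity and the continuation criterion, the smooth solution exists on $[0,T]$, with bounds depending only on the quantities in the theorem.

For general admissible data, mollify. The resulting smooth solutions are bounded in $L^\infty(0,T;\mathcal Y)$ on a common interval. The pairs $(U,u)$ are uniformly Hölder continuous in $(t,x)$, so a subsequence converges uniformly. The functions $y$ converge weakly, and $\tau\partial_ty$ is bounded in $L^\infty L^2$. We can therefore pass to the limit in the equations, the initial conditions and the bounds.

Every solution in $L^\infty\mathcal Y$ has $\nabla(U,u,r)\in L^\infty{\rm BMO}$, where $r=\nabla\Delta^{-1}y$. Lemma 4 gives uniqueness and Hölder dependence.

The approximate velocities are uniformly log-Lipschitz. So their flows $\Psi_t$ and the inverse flows converge uniformly. By mass conservation, the Jacobians are bounded above and below. Hence the approximations of $(\omega_0/\rho_0)\circ\Psi_t^{-1}$ converge in $L^1$. Any uniform bound on

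$$\big\|\omega/\rho-(\omega_0/\rho_0)\circ\Psi_t^{-1}\big\|_\infty$$

therefore passes to the limit. For $(E)$ this quantity is zero. ∎

## 9. Proof of Theorem 2

By the approximation argument just given, it suffices to treat smooth solutions. Suppose that on $[0,T]$,

$$\|U-\bar U\|_\infty+\|u\|_\infty+N\le\varepsilon,\tag{9.1}$$

where $\delta\le\varepsilon\ll1$. We take $K=1$, so all constants below are independent of $\varepsilon$, $\delta$ and $T$. Bars denote values at $\bar U$.

**Step 1: the mean values.** The integrals of $\rho$, $\rho u$ and $\rho(e+|u|^2/2)$ are conserved. The oscillations of $U$ and $u$ are $O(N)$. The map $U\mapsto(\rho,\rho e)$ is a local diffeomorphism. Therefore

$$\|U-\bar U\|_\infty+\|u\|_\infty\lesssim\delta+N.\tag{9.2}$$

By (3.1) and $\int y=0$, the mean of $DU$ is $O(\varepsilon\|DU\|)$. Hence

$$\|DU\|\lesssim\|\Lambda DU\|\lesssim\|b\|+\varepsilon Z_+.$$

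By (3.2) and $\int\det\nabla u=0$, the mean of $a_1$ is $O(\varepsilon Z)$. Write $a_1^\circ$ for $a_1$ minus its mean. Since $Z_+\le Z+\varepsilon^2$, we obtain

$$Z\lesssim\|z\|+\|a_1^\circ\|+\|b\|+\varepsilon^3,\qquad Z^2\lesssim\mathcal E+\varepsilon^6.\tag{9.3}$$

**Step 2: decay of the sound waves.** Put

$$L_\varepsilon=L+\varepsilon,\qquad\mathcal R=L_\varepsilon(Z+\varepsilon^2),\qquad\bar z=a_2-\bar\gamma a_1=z+O_2(\varepsilon Z).$$

Up to errors of size $O(\mathcal R)$ in $H^{-1}$, the relations (6.5) read

$$\partial_ta_1=-\Lambda(\bar\alpha b_1+\bar\beta b_2),\qquad\tau\partial_t\bar z=-\bar\nu\Lambda b_2-\bar z,$$

$$\partial_tb_1=\Lambda a_1,\qquad\partial_tb_2=\Lambda(\bar z+\bar\gamma a_1).$$

Three facts justify this. Strain operators map $L^2$ into $L^{4/3}\subset H^{-1}$. The transport terms satisfy $u\cdot\nabla v=\operatorname{div}(uv)-v\operatorname{div}u$. Multiplication by $f(U)-f(\bar U)$ has norm $O(\varepsilon)$ on $H^{-1}$.

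Define

$$I_1=\tau\langle\bar z,\Lambda^{-1}b_2\rangle,\qquad I_2=-\langle b_2,\Lambda^{-1}a_1\rangle,\qquad I_3=\langle a_1,\Lambda^{-1}b_1\rangle.$$

These are $O(\mathcal E)$. For every $\tau\ge0$, the equations above give

$$\begin{aligned}I_1'&\le-\bar\nu\|b_2\|^2+C(\|z\|+\mathcal R)Z,\\ I_2'&\le-\bar\gamma\|a_1^\circ\|^2+C(\|z\|+\|b_2\|+\mathcal R)Z,\\ I_3'&\le-\bar\alpha\|b_1\|^2+\|a_1^\circ\|^2+C(\|b_2\|+\mathcal R)Z.\end{aligned}$$

For small $\lambda>0$, let $\mathcal F=\mathcal E+\lambda^4I_1+\lambda^6I_2+\lambda^7I_3\sim\mathcal E$. By (6.7) and Young's inequality,

$$\mathcal F'+c\big(\|z\|^2+\lambda^4\|b_2\|^2+\lambda^6\|a_1^\circ\|^2+\lambda^7\|b_1\|^2\big)\le C\lambda^8Z^2+C(\mathcal RZ+\mathcal R^2).$$

By (9.3), we can fix $\lambda$ so small that

$$\mathcal F'+cZ^2\lesssim\mathcal RZ+\mathcal R^2+\varepsilon^6.$$

Using Young's inequality and (9.3) once more,

$$\mathcal F'+\big(c-C(L_\varepsilon+L_\varepsilon^2)\big)\mathcal F\lesssim L_\varepsilon^2\,\varepsilon^4.$$

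By Corollary 10, $\int_IL_\varepsilon^2\lesssim\varepsilon^2$ whenever $|I|\le1$. Gronwall's lemma now gives

$$Z(t)\lesssim\Theta(t):=\delta e^{-ct}+\varepsilon^3.$$

By (6.3), (6.1) and (3.3), in this order,

$$\|\nabla U\|_{H^1}\lesssim\Theta+\varepsilon^2,\qquad\|DU\|_{H^1}+\|\nabla\theta\|_{H^1}\lesssim\Theta.\tag{9.4}$$

**Step 3: pointwise bounds.** Let $I=[j,j+1]\cap[0,T]$. We claim that

$$\|\nabla\sigma\|_{L^4(I;L^\infty)}\lesssim\Theta(j)+\varepsilon^2,\qquad\|\nabla\theta\|_{L^4(I;L^\infty)}\lesssim\Theta(j).\tag{9.5}$$

The first bound is Corollary 10. For $\tau=0$, the second follows from (7.1).

For $\tau>0$, we first subtract the part of the density that balances the vortical motion. Let $F=2\alpha^{-1}\det\nabla u$, and let $\langle F\rangle$ be its mean. Since $\int\det\nabla u=0$, we have $\langle F\rangle=O(\varepsilon^3)$. Solve $\Delta\Pi=F-\langle F\rangle$, and apply Lemma 9 with

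$$Y=DU,\qquad X=(\nabla(\sigma-\Pi),\nabla\theta).$$

In $f=DY-A\operatorname{div}X$, the determinant cancels. The remaining terms are linear in $DU$, quadratic in $\partial U$, or multiples of $\langle F\rangle$. By (9.4), $\|f\|_8\lesssim\Theta$. Consequently $\|X\|_{H^1}\lesssim\|a\|+\|f\|\lesssim\Theta$.

The other source is $g=-\nabla u_k\,\partial_kU-(D\nabla\Pi,0)$, where

$$D\nabla\Pi=\nabla\Delta^{-1}(DF+F\operatorname{div}u)-\mathbb Q(uF)+u\cdot\nabla\nabla\Pi.$$

The last two terms are $O_8(\varepsilon^3)$. The formula for $D\det\nabla u$ in Lemma 7 gives

$$\|DF+F\operatorname{div}u\|_{8/5}\lesssim\varepsilon\|\nabla U\|_{H^1}+\varepsilon^3\lesssim\Theta.$$

Since $W^{1,8/5}\subset L^8$, we get $\|g\|_8\lesssim\Theta$. Lemma 9 proves (9.5).

**Step 4: the vorticity.** By (3.4) and (9.5),

$$\int_0^t\|D(\omega/\rho)\|_\infty\lesssim\sum_{0\le j\le t}(\Theta(j)+\varepsilon^2)\,\Theta(j)\lesssim\varepsilon^2+\varepsilon^5t.\tag{9.6}$$

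Combining this with (9.2) and (9.4), we find $C_1\ge1$ such that

$$\|U-\bar U\|_\infty+\|u\|_\infty+N\le C_1(\delta+\varepsilon^2+\varepsilon^5t).$$

Choose $\varepsilon=4C_1\delta$. If $\delta$ is small and $t\le(4C_1\varepsilon^4)^{-1}$, the right side is at most $3\varepsilon/4$. This strictly improves (9.1). By continuity, Corollary 10 and the continuation criterion, the solution exists up to time $c\delta^{-4}$. The stated bounds follow from (9.1), (9.4), (9.6) and (3.1). ∎

## References

1. F. Angeles, *Non-hyperbolicity of the inviscid Cattaneo–Christov system for compressible fluid flow in several space dimensions*, arXiv:2109.09652.
2. H. Bahouri, J.-Y. Chemin, *Équations d'ondes quasilinéaires et estimations de Strichartz*, Amer. J. Math. 121 (1999).
3. K. Beauchard, E. Zuazua, *Large time asymptotics for partially dissipative hyperbolic systems*, Arch. Ration. Mech. Anal. 199 (2011).
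4. C. I. Christov, *On frame indifferent formulation of the Maxwell–Cattaneo model of finite-speed heat conduction*, Mech. Res. Commun. 36 (2009).
5. J. Cohen, *A sharp estimate for a multilinear singular integral in $\mathbb R^n$*, Indiana Univ. Math. J. 30 (1981).
6. R. Coifman, R. Rochberg, G. Weiss, *Factorization theorems for Hardy spaces in several variables*, Ann. of Math. 103 (1976).
7. T. Crin-Barat, S. Kawashima, J. Xu, *The Cattaneo–Christov approximation of Fourier heat-conductive compressible fluids*, arXiv:2404.07809.
8. A. Dutrifoy, T. Hmidi, *The incompressible limit of solutions of the two-dimensional compressible Euler system with degenerating initial data*, Comm. Pure Appl. Math. 57 (2004).
9. F. Fanelli, *Yudovich theory under geometric regularity for density-dependent incompressible fluids*, arXiv:2506.23365.
10. Z. Hassainia, *On the 2D isentropic Euler system with unbounded initial vorticity*, arXiv:1310.4710.
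11. T. Kato, *The Cauchy problem for quasi-linear symmetric hyperbolic systems*, Arch. Ration. Mech. Anal. 58 (1975).
12. M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).
13. J. Luk, J. Speck, *Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity*, Invent. Math. 214 (2018).
14. P. Qu, Y. Wang, *Global classical solutions to partially dissipative hyperbolic systems violating the Kawashima condition*, arXiv:1508.02867.
15. Y. Shizuta, S. Kawashima, *Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation*, Hokkaido Math. J. 14 (1985).
16. T. Sideris, *Delayed singularity formation in 2D compressible flow*, Amer. J. Math. 119 (1997).
17. T. Tao, *Geometric renormalization of large energy wave maps*, Journées Équations aux Dérivées Partielles (2004).
18. V. I. Yudovich, *Non-stationary flow of an ideal incompressible liquid*, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
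19. H. Zhang, *Low regularity solutions of two-dimensional compressible Euler equations with dynamic vorticity*, arXiv:2012.01060.
20. H. Zhang, *Improved local well-posedness in Sobolev spaces for two-dimensional compressible Euler equations*, arXiv:2512.08581.
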